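\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\textup{\textsc{cost}}}
\newcommand{\opt}{\textup{\textsc{opt}}}
\newcommand{\bt}{\textup{\textsc{Branched Transport}}}
\newcommand{\DEF}[1]{\textbf{\emph{#1}}}

\title{An Efficient Approximation Scheme for Branched Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a set of $n$ sources and sinks in $\RR^d$ with prescribed masses, and let $0<\alpha<1$. We look for a cheapest network that carries the mass from the sources to the sinks, where sending $x$ units along a segment of length $\ell$ costs $\ell x^\alpha$ and branching points may be placed anywhere. The question goes back to Gilbert (1967) and is known as the \emph{Gilbert--Steiner problem} or \emph{branched optimal transport}. To our knowledge, the best polynomial-time guarantees so far are a logarithmic ratio in general and a constant ratio for a single sink. We prove the following.
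\begin{itemize}
\item In every graph, shifting an exponential grid over the flow values splits the problem into almost independent subproblems, each needing only a constant number of flow values.
\item For all constants $d$ and $\alpha$, the problem has a randomized efficient polynomial-time approximation scheme. The numbers of sources and sinks are arbitrary, and masses and coordinates are given in binary.
\item On graphs of bounded treewidth there is a deterministic scheme of the same kind.
\end{itemize}
\end{abstract}

\section{Introduction}

A \emph{flow} in $\RR^d$ is a finite set of directed segments, each carrying some amount of mass. In the problem \bt\ we are given a set $P\subset\RR^d$ of $n$ \emph{terminals} with nonzero masses $\mu(p)$ that sum to zero. A flow $F$ is feasible if its net inflow $\partial F$ equals $\mu(p)$ at each terminal $p$ and vanishes at all other points. The task is to approximate
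\[
  \opt := \inf_{\partial F=\mu}\ \sum_{e} \ell(e)\,|F(e)|^\alpha
\]
and to find a flow of about this cost. Here $\ell(e)$ is the length of the segment $e$, and $|F(e)|$ is the mass on it.

\paragraph*{Motivation}
The exponent $\alpha<1$ expresses an economy of scale: one large pipe is cheaper than two small ones. Gilbert~\cite{Gil67} introduced the model for communication networks. Xia~\cite{Xia03} developed it as a branched form of optimal transport, and it is now a standard model of pipelines, river basins and vascular systems~\cite{BCM09}.

The two ends of the range of $\alpha$ are well understood. For $\alpha=1$ we obtain the transportation problem, which is a linear program. For $\alpha=0$ and a single sink we obtain the Euclidean Steiner tree problem, which is NP-hard~\cite{GGJ77} and has an approximation scheme~\cite{Aro98}. For the exponents in between, the methods in use enumerate tree topologies, search them heuristically~\cite{LFH22}, or minimize a nonconvex approximation of the cost~\cite{OS11}. This raises the question whether a $(1+\eps)$-approximation can be guaranteed in polynomial time.

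\smallskip
We show that it can, for every fixed $\alpha\in(0,1)$ and in every fixed dimension. Moreover, the degree of the polynomial does not depend on $\eps$, so we obtain an efficient polynomial-time approximation scheme (EPTAS). Section~\ref{sec:results} has the precise bounds.

\subsection{Further Related Work}

\paragraph*{Buy-at-Bulk Network Design}
On graphs, our problem is the single-commodity case of buy-at-bulk network design. Tree embeddings give a logarithmic approximation ratio~\cite{AA97,FRT04}. For a single sink, constant ratios are known~\cite{GMM01,GR10}.

The closest geometric results that we know concern networks built from links of given capacities. Czumaj et al.~\cite{CCG11} gave a quasi-polynomial-time scheme for such networks in the plane, with a single sink and polynomially bounded demands. For one link type and polynomially bounded demands, Adamaszek et al.~\cite{ACLW18} gave a quasi-polynomial-time scheme for many sinks, and a polynomial-time scheme for one sink and small capacity. The cost functions in these two papers are step functions, and our results do not cover them. For the cost $x^\alpha$ we know of no earlier polynomial-time scheme, even with one sink and unit masses in the plane.

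\paragraph*{Shifting on an Exponential Grid}
Our starting point is the EPTAS of Bringmann, Cabello and Emmerich~\cite{BCE17} for selecting anchored boxes whose union has maximum volume. They apply the shifting technique of Hochbaum and Maass~\cite{HM85} on a logarithmic scale. The resulting subproblems overlap, but the overlap is so small that they can be solved separately, and each has only a constant number of distinct coordinates after rounding. We apply this idea to the values of a flow.

\paragraph*{Geometric Approximation Schemes}
We also use the shifted dissection, portals and patching of Arora~\cite{Aro98}. Charging a crossing to nearby crossings, so that just one per facet needs an exact position, adapts the sparsity-sensitive patching of Kisfaludi-Bak, Nederlof and W\k{e}grzycki~\cite{KNW21} to weighted edges. Treating badly cut edges separately, and improving a reference solution, is in the spirit of Cohen-Addad, Feldmann and Saulpic~\cite{CFS21}. The truncated costs $\min\{x,M\}$ in our analysis appear in the work of Goel and Estrin~\cite{GE05}.

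\subsection{Our Results}\label{sec:results}

We give a randomized $(1+\eps)$-approximation algorithm for \bt\ with running time $2^{O(\eps^{-2d-1})}N^{O(1)}$, where $N$ is the bit length of the input (Section~\ref{sec:eptas}). It works for $x^\alpha$ and for every other concave cost whose growth stays bounded away from constant and from linear. On graphs of treewidth $w$ we obtain a deterministic algorithm with running time $2^{O(w/\eps+w\log w)}N^{O(1)}$ (Section~\ref{sec:tw}).

The main obstacle is that a dynamic program has to remember how much mass crosses each portal. There can be exponentially many possible amounts, and rounding them violates flow conservation. In Section~\ref{sec:shift} we instead write the values of some feasible flow in a large constant base, with a shifted radix point. Each digit position defines a transport problem of its own. We show that these problems can be solved separately, with small integer values, even if the flow we started from is far from optimal. Adding up their solutions removes all but an $O(\eps)$-fraction of the excess cost, so it suffices to repeat this step.

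Section~\ref{sec:light} provides the geometric part. It reroutes any flow so that it leaves each cell of a dissection at only a few points.

\section{Preliminaries}

We replace $x^\alpha$ by any concave function $\varphi\colon\RR_{\ge0}\to\RR_{\ge0}$ with $\varphi(0)=0$ and $\varphi(1)>0$ such that, for some constant $\eta>0$,
\begin{equation}\label{eq:regular}
  (1+\eta)\,\varphi(x)\le\varphi(2x)\le(2-\eta)\,\varphi(x)\qquad\text{for all }x\ge0 .
\end{equation}
For $x^\alpha$ we can take $\eta=\min\{2^\alpha-1,\,2-2^\alpha\}$. The $O$-notation hides constants that depend on $d\ge2$ and $\eta$. By concavity, $\varphi$ is nondecreasing and subadditive, and $\varphi(x)/x$ is nonincreasing. Concavity and \eqref{eq:regular} also give
\begin{equation}\label{eq:merge}
  \varphi(x+y)-\varphi(x)\le\varphi(2y)-\varphi(y)\le(1-\eta)\,\varphi(y)\qquad\text{for }x\ge y\ge 0 .
\end{equation}

Consider an undirected graph with edge lengths $\ell(e)\ge0$. A \emph{flow} is a finitely supported function on the oriented edges with $F(u,v)=-F(v,u)$. We set
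\[
  \partial F(v):=\sum_u F(u,v),\qquad \cost(F):=\sum_e\ell(e)\,\varphi(|F(e)|),
\]
where the second sum counts each undirected edge once. We have $\cost(F+F')\le\cost(F)+\cost(F')$. A flow \emph{on} a set $X\subseteq\RR^d$ is a flow in the complete graph on $X$ with Euclidean lengths. A function is \emph{$M$-integral} if its values are integer multiples of $M$.

The following fact about concave costs is classical~\cite{Zan68}.

\begin{lemma}[Forests]\label{lem:forest}
Every flow can be turned into a flow with the same boundary and no larger cost whose support is a forest. If the boundary is $M$-integral, then so is every such flow.
\end{lemma}
\begin{proof}
Push $t$ units around a cycle of the support. On the maximal interval around $t=0$ in which no edge changes its sign, the cost is concave in $t$. If this interval is unbounded in one direction, then the cost is nondecreasing in that direction. So at some finite endpoint the cost is at most the original one, and there an edge vanishes. Repeat until no cycle is left. In a forest, the value on an edge is, up to sign, the sum of the boundary values on one side of it.
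\end{proof}

The input is rational. After scaling coordinates, masses and $\varphi$, we may assume that $P\subseteq\{0,\dots,\Delta_0\}^d$, that the masses are integers, and that $\varphi(1)=1$. Let $U:=\sum_p|\mu(p)|$. A feasible flow on a forest has integer values of size at most $U$ and contains a path between two terminals. Hence $\opt\ge1$.

Throughout, $\delta\le1/2$ is a power of two, which we eventually choose as a small constant times $\eps$. We assume that $\varphi$ can be evaluated to relative error $\xi$ in time polynomial in $1/\xi$ and the bit length of the argument, as is the case for $x^\alpha$.

\section{Shifting on the Flow Values}\label{sec:shift}

The results of this section hold in an arbitrary graph. We first define the grid and show that its boundaries are cheap for some offset. Then we compare the subproblems defined by a given flow with those defined by an optimal flow.

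\subsection{The Exponential Grid}

Let $\tau:=\lceil4/(\eta\delta)\rceil$. For an \DEF{offset} $o\in\{1,\dots,\tau\}$, the \DEF{grid values} are
\[
  M_0:=1,\qquad M_j:=2^{o+(j-1)\tau}\quad\text{for }j\ge1 .
\]
Each ratio $M_{j+1}/M_j$ is an integer of size at most $2^\tau$. For a flow $F$, let $[F]_M$ be obtained by rounding each value towards zero to a multiple of $M$. The \DEF{digits} of a flow $F$ with integer values are
\[
  D_j(F):=[F]_{M_j}-[F]_{M_{j+1}}\qquad\text{for }j\ge0 .
\]
They sum to $F$. The digit $D_j(F)$ is $M_j$-integral, and its values have size less than $M_{j+1}$.

We measure the damage done by cutting at $M$ with the quantity
\[
  b_M(F):=\varphi(M)\sum_e\ell(e)\min\{|F(e)|/M,\,1\}.
\]
It plays the part of the thick grid boundaries in~\cite{BCE17}, since only edges whose value is close to $M$ on a logarithmic scale contribute a noticeable share of their cost.

\begin{lemma}[Grid boundaries are cheap]\label{lem:boundary}
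Every flow $F$ satisfies $\sum_{k\ge1}b_{2^k}(F)\le\frac4\eta\,\cost(F)$.
\end{lemma}
\begin{proof}
Consider an edge with value $x>0$. By the first inequality of \eqref{eq:regular},
\[
  \sum_{2^k\le x}\varphi(2^k)\le\varphi(x)\sum_{i\ge0}(1+\eta)^{-i}=\frac{1+\eta}{\eta}\,\varphi(x).
\]
By the second inequality, $\varphi(2^k)/2^k$ shrinks by a factor $1-\eta/2$ or more when $k$ increases by one. For $2^k>x$ it is at most $\varphi(x)/x$. Therefore $\sum_{2^k>x}x\,\varphi(2^k)/2^k\le\frac2\eta\varphi(x)$. The two bounds add up to at most $\frac4\eta\varphi(x)$.
\end{proof}

\subsection{Almost Independent Subproblems}

Two flows with the same boundary can have truncations with very different boundaries. The next lemma shows that the difference can be repaired cheaply, without using any values below $M$.

\begin{lemma}[Exchanging truncations]\label{lem:exchange}
Let $\partial F=\partial F^*$ and $M>0$. There is an $M$-integral flow $E$ with values of size at most $2M$, supported in the union of the supports of $F$ and $F^*$, such that
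\[
  \partial E=\partial[F]_M-\partial[F^*]_M\qquad\text{and}\qquad\cost(E)\le b_M(F)+b_M(F^*).
\]
\end{lemma}
\begin{proof}
Let $R:=F-[F]_M$ and $R^*:=F^*-[F^*]_M$. On each edge we have $|R(e)|\le\min\{|F(e)|,M\}$, and likewise for $R^*$. Since $\partial F=\partial F^*$, the flow $R^*-R$ has boundary $\partial[F]_M-\partial[F^*]_M$, which is $M$-integral.

Orient each edge in the support of $R^*-R$ so that its value is positive, and give it capacity $2M$ and cost $\ell(e)$ per unit. The minimum-cost flow problem with the above boundary is feasible, as $R^*-R$ shows. A feasible minimum-cost flow problem with $M$-integral capacities and demands has an $M$-integral optimal solution~\cite{Sch03}. Call it $E$. Its nonzero values have size at least $M$, so
\[
  \cost(E)\le\frac{\varphi(M)}M\sum_e\ell(e)|E(e)|\le\frac{\varphi(M)}M\sum_e\ell(e)\big(|R(e)|+|R^*(e)|\big)\le b_M(F)+b_M(F^*).\qedhere
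\]
\end{proof}

We can now prove the central lemma. In the application, $F$ is the current solution and $F^*$ is an unknown near-optimal one.

\begin{lemma}[Solving the digits separately]\label{lem:digits}
Let $F$ and $F^*$ be flows with integer values and $\partial F=\partial F^*$. For some offset there are flows $C_0,C_1,\dots$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\partial C_j=\partial D_j(F)$;
\item $C_j$ is $M_j$-integral, has values of size at most $5\cdot2^\tau M_j$, and is supported in the union of the supports of $F$ and $F^*$;
\item $\sum_j\cost(C_j)\le(1+3\delta)\,\cost(F^*)+2\delta\,\cost(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each power $2^k$ with $k\ge1$ is a grid value for exactly one offset. By Lemma~\ref{lem:boundary} and the choice of $\tau$, some offset satisfies
\begin{equation}\label{eq:offset}
  \sum_{j\ge1}\big(3b_{M_j}(F^*)+2b_{M_j}(F)\big)\le\delta\big(3\,\cost(F^*)+2\,\cost(F)\big).
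\end{equation}
Fix this offset. For $j\ge1$ let $E_j$ be the flow of Lemma~\ref{lem:exchange} for $M=M_j$. Let $E_0:=0$, which has the same properties for $M_0=1$. Define
\[
  C_j:=D_j(F^*)+E_j-E_{j+1}.
\]
In $\partial C_j$ all terms involving $F^*$ cancel, and $\partial[F]_{M_j}-\partial[F]_{M_{j+1}}$ remains. This proves (i). The values of $C_j$ have size at most $M_{j+1}+2M_j+2M_{j+1}\le5\cdot2^\tau M_j$, and the other claims of (ii) hold for each of the three summands.

For (iii), consider an edge with $M_k\le|F^*(e)|<M_{k+1}$. Its digits above position $k$ vanish, its digit $k$ has size at most $|F^*(e)|$, and each digit $j<k$ has size less than $M_{j+1}\le|F^*(e)|$. Hence
\[
  \sum_{j\ge0}\cost(D_j(F^*))\le\cost(F^*)+\sum_{j\ge1}b_{M_j}(F^*).
\]
Each $E_j$ occurs in two of the flows $C_0,C_1,\dots$. By subadditivity and Lemma~\ref{lem:exchange}, the sum $\sum_j\cost(C_j)$ exceeds $\cost(F^*)$ by at most the left side of \eqref{eq:offset}.
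\end{proof}

\section{Light Flows in $d$ Dimensions}\label{sec:light}

We first restrict the branching points to a set of polynomial size. Then we define a graph in which passing from a cell of a dissection to its parent is an explicit edge. When Lemma~\ref{lem:digits} is applied in this graph, it bounds the amounts that a dynamic program has to store.

\subsection{The Point Set}

Let $\theta$ and $\gamma$ be the largest powers of two that are at most $\delta/n^3$ and $\delta/(nU)$, respectively. Define $X:=X_1\times\dots\times X_d$, where
\[
  X_i:=\{\,p_i+t\,2^k\mid p\in P,\ t,k\in\ZZ,\ |t|\le1/\theta,\ \gamma\le2^k\le2\Delta_0\,\}.
\]
Then $P\subseteq X$ and $|X|=(N/\delta)^{O(1)}$.

\begin{lemma}[Candidate points]\label{lem:points}
There is a feasible flow on $X$ with integer values and cost at most $(1+O(\delta))\,\opt$.
\end{lemma}
\begin{proof}
Take a feasible flow of cost at most $(1+\delta)\opt$. Project its vertices to the cube $[0,\Delta_0]^d$, apply Lemma~\ref{lem:forest}, and shortcut all non-terminals of degree two. The resulting flow $F$ is no more expensive. It has integer values and fewer than $2n$ edges.

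Let $v$ be a non-terminal vertex, let $p$ be its nearest terminal, and let $\rho:=|v-p|$. For each $i$, take the smallest $2^k\ge\max\{\gamma,\theta|v_i-p_i|\}$ and round $v_i-p_i$ to the nearest multiple of $2^k$. This moves $v$ to a point of $X$ at distance at most $\sqrt d\,(\gamma+2\theta\rho)$.

Let $e$ be an edge at $v$. Decompose $F$ into directed paths from sources to sinks. Paths in a forest are unique, so at most $n^2$ paths are needed, and one of them carries at least $|F(e)|/n^2$ through $e$. Its length is at least $\rho$. Thus $\rho\,\varphi(|F(e)|)\le n^2\cost(F)$. We also have $\varphi(|F(e)|)\le U$. Summing over the at most $4n$ ends of edges, moving all non-terminals increases the cost by at most
\[
  4n\sqrt d\,\big(\gamma U+2\theta n^2\cost(F)\big)\le4\sqrt d\,\delta\,\big(1+2\,\cost(F)\big)=O(\delta)\,\opt.\qedhere
\]
\end{proof}

From now on we scale by $1/\gamma$ and translate, so that $X\subseteq\{0,\dots,\Delta-1\}^d$ for a power of two $\Delta$ with $\log\Delta=O(N^{O(1)}+\log(1/\delta))$. The bound $\opt\ge1$ remains valid.

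\subsection{The Layer Graph}

Choose a shift $a\in\{0,\dots,\Delta-1\}^d$ uniformly at random. For $h\in\{1,2,4,\dots,2\Delta\}$, a \DEF{cell} of side $h$ is a cube $\prod_i[k_ih-a_i,\,(k_i+1)h-a_i)$ with $k\in\ZZ^d$ that contains a point of $X$. The cells form a tree under inclusion, with a single root of side $2\Delta$. We write $Q_h(x)$ for the cell of side $h$ that contains $x$.

For an axis $i$ and $z\in\{1,\dots,\Delta-1\}$, the \DEF{hyperplane} $H=(i,z)$ separates the points with $x_i<z$ from those with $x_i\ge z$. Its \DEF{level} $\lambda(H)$ is the largest power of two dividing $z+a_i$. The level depends only on $a_i$, and
\begin{equation}\label{eq:level}
  \Pr[\lambda(H)\ge y]\le1/y\qquad\text{for all }y>0 .
\end{equation}
Two distinct points $p,q\in X$ are separated by $\|p-q\|_1$ hyperplanes. The largest level $s$ among these is the \DEF{cut level} of $pq$. It satisfies $Q_s(p)\ne Q_s(q)$ and $Q_{2s}(p)=Q_{2s}(q)$.

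Divide each cell $Q$ of side $h$ into subcubes of side $\max\{1,\delta^2h\}$, and pick one point of $X$ in each subcube that contains one. These points are the \DEF{portals} of $Q$. There are at most $\delta^{-2d}$ of them. For $x\in X\cap Q$,  let $\pi_Q(x)$ be the portal in the subcube of $x$, so that $|x-\pi_Q(x)|\le\sqrt d\,\delta^2h$.

The \DEF{layer graph} $\Lambda$ has a vertex $(Q,x)$ for each cell $Q$ and each $x\in X\cap Q$. The vertices with first entry $Q$ form the \emph{layer} of $Q$. There are two kinds of edges:
\begin{itemize}
\item a \emph{move} joins $(Q,x)$ and $(Q,y)$ and has length $|x-y|$;
\item a \emph{lift} joins $(Q,x)$ and $(Q',x)$, where $Q'$ is the parent of $Q$, and has length $0$.
\end{itemize}
We identify $x\in X$ with the vertex $(Q_1(x),x)$. By subadditivity, the projection $(Q,x)\mapsto x$ turns a flow in $\Lambda$ with boundary $\mu$ into a feasible flow on $X$ of no larger cost.

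Suppose that we choose for each cell $Q$ a set $Z(Q)\subseteq X\cap Q$ of \DEF{exits}, consisting of all its portals and at most $t$ further points. A flow in $\Lambda$ is \DEF{$t$-light} if there is such a choice for which
\begin{itemize}
\item the flow uses lifts from $Q$ to its parent only at points of $Z(Q)$, and
\item the flow uses moves in the layer of $Q$ only between exits of $Q$ and exits of its children.
\end{itemize}
Any flow supported in the union of the supports of two $t$-light flows is $2t$-light.

\subsection{The Rerouting}

\begin{lemma}[Making a flow light]\label{lem:light}
Let $F$ be a flow on $X$ with integer values. For each shift $a$ we can compute in polynomial time a $2d$-light flow $\tilde F$ in $\Lambda$ with integer values and $\partial\tilde F=\partial F$, such that
\[
  \Ex_a[\cost(\tilde F)]\le(1+O(\delta))\,\cost(F).
\]
\end{lemma}
\begin{proof}
We replace each edge of $F$ by a walk in $\Lambda$ and send its value along that walk. The flow $\tilde F$ is the sum of these flows. We write $f_e:=|F(e)|$.

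\emph{Routes.} Let $p,q\in X$ have cut level $s$. A \emph{route} from $p$ to $q$ is given by points $u_h\in X\cap Q_h(p)$ and $v_h\in X\cap Q_h(q)$ for $h=1,2,4,\dots,s$. Necessarily $u_1=p$ and $v_1=q$. The corresponding walk lifts $u_1$ to $Q_2(p)$, moves to $u_2$, lifts $u_2$ to $Q_4(p)$, and so on. After lifting $u_s$ to the common cell $Q_{2s}(p)$ it moves to $v_s$, and then it descends to $q$ in the same manner. To obtain a light flow, it suffices that each $u_h$ and $v_h$ is an exit of its cell of side $h$.

The \emph{portal route} takes $u_h=\pi_{Q_h(p)}(p)$ and $v_h=\pi_{Q_h(q)}(q)$. By the triangle inequality its length is at most
\begin{equation}\label{eq:portal}
  |p-q|+2\sum_{h}\big(|u_h-p|+|v_h-q|\big)\le|p-q|+8\sqrt d\,\delta^2s .
\end{equation}

\emph{Good and bad edges.} An edge $e$ of $F$ is \emph{bad} if its cut level exceeds $\ell(e)/\delta$, and \emph{good} otherwise. By \eqref{eq:level} and a union bound, $e$ is bad with probability at most $\sqrt d\,\delta$. Good edges take their portal routes. By \eqref{eq:portal}, these cost at most $(1+8\sqrt d\,\delta)\,\cost(F)$ in total.

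Independently of $a$, fix for every edge $e$ of $F$ a path between its endpoints that changes one coordinate at a time. It consists of at most $d$ axis-parallel \emph{segments}, and its corners lie in $X$ because $X$ is a product set. Each of these segments has length at most $\ell(e)$, and we give it the value $f_e$. A bad edge $e$ is replaced by its segments. Those with cut level at most $\ell(e)/\delta$ take their portal routes, which have length $O(\ell(e))$. The remaining segments of bad edges are \emph{special}.

\emph{Heavy and light tiles.} Fix a hyperplane $H=(i,z)$, and let $\mathcal S(H)$ be the set of segments that cross $H$, taken over \emph{all} edges of $F$. A \emph{tile} is a cube of the shifted dyadic subdivision in the $d-1$ coordinates other than $i$. Each segment of $\mathcal S(H)$ projects along axis $i$ to a single point. Let $m(T)$ be the total value of the segments of $\mathcal S(H)$ that project into the tile $T$. We consider only tiles with $m(T)>0$.

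Among the children of a tile, call one with the largest $m$ \emph{heavy} and the others \emph{light}, breaking ties lexicographically. None of this depends on $a_i$. Adding the light children of $T$ to the heavy one in turn, \eqref{eq:merge} gives
\[
  \eta\sum_{T'\text{ light child of }T}\varphi(m(T'))\ \le\sum_{T'\text{ child of }T}\varphi(m(T'))\ -\ \varphi(m(T)).
\]
Summed over all tiles $T$ of side at least $2$, the right side telescopes to at most the sum of $\varphi(m(T'))$ over the tiles of side $1$. By subadditivity, that sum is at most the sum of $\varphi(f_e)$ over the segments in $\mathcal S(H)$. The segments of an edge $e$ cross at most $\sqrt d\,\ell(e)$ hyperplanes altogether. Hence, if the light tiles of each hyperplane are taken with respect to its own function $m$,
\begin{equation}\label{eq:tiles}
  \sum_H\ \sum_{T\text{ light}}\varphi(m(T))\le\frac{\sqrt d}{\eta}\,\cost(F)\qquad\text{for every shift }a.
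\end{equation}

Descending from a tile $T$ through heavy children leads to a single point $r(T)$, the projection of some segment. Let $z^-$ be the largest element of $X_i$ below $z$, and let $z^+$ be the smallest element of $X_i$ that is at least $z$. Extending $r(T)$ by the $i$-th coordinate $z^-$ or $z^+$ gives points $r^-(T),r^+(T)\in X$.

If a facet of a cell $Q$ lies on $H$ and projects to $T$, we declare $r^-(T)$ or $r^+(T)$ to be an exit of $Q$, whichever lies in $Q$ (if any). This gives each cell at most $2d$ exits besides its portals.

\emph{Routes of special segments.} Let $pq$ be a special segment of an edge $e$. Let $H=(i,z)$ be a hyperplane of maximum level $s$ that it crosses, say with $p_i<z\le q_i$. Let $h_0$ be the smallest power of two with $h_0\ge\ell(e)$. Then $h_0<2\ell(e)<s$.

For $h_0\le h\le s$, the cells $Q_h(p)$ and $Q_h(q)$ share a facet on $H$, because $h$ divides $z+a_i$ and $q_i-p_i\le h$. Let $T_h$ be the tile that this facet projects to. Since $p_i\le z^-<z^+\le q_i$, we have $r^-(T_h)\in Q_h(p)$, $r^+(T_h)\in Q_h(q)$ and $z^+-z^-\le\ell(e)$.

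Let $h_1$ be the smallest power of two in $[h_0,s)$ such that $h_1\ge\delta s$ and $T_{h_1}$ is light. If there is none, let $h_1:=s$. We take the route
\[
  u_h:=\begin{cases}
    \pi_{Q_h(p)}(p)&\text{if }h<h_0,\\
    r^-(T_h)&\text{if }h_0\le h\le h_1,\\
    \pi_{Q_h(p)}\big(r^-(T_{h_1})\big)&\text{if }h_1<h\le s,
  \end{cases}
\]
and define $v_h$ in the same way from $q$ and $r^+$. All these points are exits, so $\tilde F$ is $2d$-light. Every edge has been replaced by a walk between its endpoints, so $\partial\tilde F=\partial F$.

\emph{Cost of special segments.} We cut each such route into parts. If several routes share a part, we pay for their combined value only once. By subadditivity, the costs of different parts can be added. We write $h(T)$ for the side of a tile $T$.
\begin{enumerate}[label=(\alph*)]
\item The parts from $p$ to $u_{h_0}$ and from $v_{h_0}$ to $q$ have length $O(h_0)=O(\ell(e))$, since a move in a cell of side $h$ has length at most $\sqrt d\,h$. We charge $O(\ell(e)\varphi(f_e))$ to $e$.
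\item Consider the steps between $u_h$ and $u_{2h}$ and between $v_{2h}$ and $v_h$, for $h_0\le h<h_1$. If $T_h$ is heavy, they have length zero. If $T_h$ is light, then $h<\delta s$, and they have length $O(h)$. These two moves are determined by $H$ and $T=T_h$, and the routes that share them in this way have total value at most $m(T)$. We charge $O(h(T)\varphi(m(T)))$ to the pair $(H,T)$. This happens only if $\lambda(H)>h(T)/\delta$.
\item If $h_1=s$, the part from $u_{h_1}$ to $v_{h_1}$ has length $z^+-z^-\le\ell(e)$, and we charge it to $e$. Otherwise this part is determined by $H$ and the light tile $T=T_{h_1}$. As in \eqref{eq:portal}, its length is at most $z^+-z^-+8\sqrt d\,\delta^2s$, where $\delta^2s\le\delta h(T)$. For the term $z^+-z^-$ we use subadditivity and charge at most $\ell(e)\varphi(f_e)$ to each edge $e$ involved. For the other term we charge $O(\delta h(T)\varphi(m(T)))$ to the pair $(H,T)$. This happens only if $\lambda(H)>h(T)$.
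\end{enumerate}

Each bad edge $e$ is charged $O(\ell(e)\varphi(f_e))$ in total, including the portal routes of its other segments. In expectation these charges sum to $O(\delta)\,\cost(F)$.

For a hyperplane $H=(i,z)$, condition on all coordinates of $a$ except $a_i$. This fixes its light tiles. By \eqref{eq:level}, the expected charge to a pair $(H,T)$ is
\[
  O\Big(h(T)\cdot\frac{\delta}{h(T)}+\delta h(T)\cdot\frac1{h(T)}\Big)\,\varphi(m(T))=O(\delta)\,\varphi(m(T)).
\]
By \eqref{eq:tiles}, these charges also sum to $O(\delta)\,\cost(F)$ in expectation.

Finally, the construction looks only at hyperplanes that bound a cell and at tiles that contain a segment. There are polynomially many of both.
\end{proof}

\section{Efficient Polynomial-Time Approximation Scheme}\label{sec:eptas}

We now combine the two previous sections.

\begin{theorem}\label{thm:main}
Fix a dimension $d$ and a concave cost function satisfying \eqref{eq:regular}, for example $x^\alpha$ with $0<\alpha<1$. Given an instance of \bt\ in $\RR^d$ of bit length $N$ and $0<\eps\le1/2$, we can compute in time $2^{O(\eps^{-2d-1})}N^{O(1)}$ a feasible flow that has cost at most $(1+\eps)\,\opt$ with probability at least $1/2$.
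\end{theorem}

The algorithm maintains a feasible flow $F$ on $X$ whose support is a forest. It improves $F$ in $\kappa:=\lceil\log_2(dn\Delta U/\delta)\rceil$ rounds.

\begin{enumerate}[label=(\arabic*)]
\item Construct $X$. Let $F$ be the feasible flow on a star that joins one terminal to all others.
\item Repeat $\kappa$ times:
\begin{enumerate}[label=(\arabic*)]\setcounter{enumii}{2}
\item Draw a new shift $a$, and compute the light flow $\tilde F$ of Lemma~\ref{lem:light}.
\item For each offset $o\in\{1,\dots,\tau\}$:
\begin{enumerate}[label=--]
\item Split $\tilde F$ into its digits.
\item For each nonzero digit $D_j(\tilde F)$, find a cheapest $4d$-light $M_j$-integral flow $G_j$ in $\Lambda$ with $\partial G_j=\partial D_j(\tilde F)$ whose values on lifts have size at most $5\cdot2^\tau M_j$.
\item Set $G^{(o)}:=\sum_jG_j$.
\end{enumerate}
\item Take the cheapest $G^{(o)}$, project it to $X$, and apply Lemma~\ref{lem:forest}. Replace $F$ by the result.
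\end{enumerate}\setcounter{enumi}{5}
\item Return $F$.
\end{enumerate}

The subproblems in step (4) are feasible, since $D_j(\tilde F)$ itself is a solution.

\subsection{Running Time}

The only step that needs an explanation is the computation of $G_j$.

\begin{lemma}[Dynamic program]\label{lem:dp}
Each flow $G_j$ can be computed in time $2^{O(\tau\delta^{-2d})}N^{O(1)}$.
\end{lemma}
\begin{proof}
Let $\nu:=\partial D_j(\tilde F)$. A \emph{state} of a cell $Q$ consists of its set $Z(Q)$ of exits and the values on the lifts from these exits to the parent of $Q$. The root has no such lifts. There are at most $(|X|+1)^{4d}$ choices for $Z(Q)$, and at most $10\cdot2^\tau+1$ choices for each of at most $\delta^{-2d}+4d$ values.

For each state of $Q$, we compute the cheapest way to choose exits and values in the layers of $Q$ and its descendants, so that the boundary equals $\nu$ in all these layers. We proceed bottom-up and try all combinations of states for the at most $2^d$ children of $Q$.

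A combination fixes all lifts incident to the layer of $Q$. Hence it fixes the boundary that the moves in this layer must have, and this boundary is $M_j$-integral. Let $W$ be the set of exits of $Q$ and of its children. We discard the combination unless the required boundary is supported on $W$ and sums to zero. Otherwise, by Lemma~\ref{lem:forest}, a cheapest set of moves is supported on a spanning tree of $W$, is determined by that tree, and is $M_j$-integral. We try all $|W|^{O(|W|)}$ trees and add the table entries of the children.

Since $|W|=O(\delta^{-2d})$ and $\log|W|=O(\tau)$, the time per cell is $2^{O(\tau\delta^{-2d})}N^{O(1)}$. There are at most $|X|\log_2(4\Delta)$ cells. Tracing back through the table from the best state of the root yields $G_j$.
\end{proof}

At the start of each round, $F$ is supported on a forest, so its values have size at most $U$. Thus the values of $\tilde F$ have size at most $d|X|U$, and there are $O(\log(|X|U))$ nonzero digits. The numbers of rounds and offsets are polynomial in $N$ and $1/\delta$. As $\tau=O(1/\delta)$, the total time is $2^{O(\delta^{-2d-1})}N^{O(1)}$.

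\subsection{Correctness}

\begin{lemma}[Progress in one round]\label{lem:round}
Suppose that a round starts with the flow $F$ and ends with the flow $F'$. Then $F'$ is feasible, and for a constant $c=c(d,\eta)\ge1$ we have
\[
  \Ex_a[\cost(F')]\le(1+c\delta)\,\opt+c\delta\,\cost(F).
\]
\end{lemma}
\begin{proof}
For every offset we have $\partial G^{(o)}=\sum_j\partial D_j(\tilde F)=\partial\tilde F=\mu$, so $F'$ is feasible.

Let $F^*$ be the flow of Lemma~\ref{lem:points}, and let $\tilde F^*$ be its light version from Lemma~\ref{lem:light}, for the same shift $a$ that the algorithm uses. Apply Lemma~\ref{lem:digits} in the graph $\Lambda$ to $\tilde F$ and $\tilde F^*$. This yields an offset $o$ and flows $C_j$.

Each $C_j$ is supported in the union of the supports of two $2d$-light flows, so it is $4d$-light. By (i) and (ii), it is a solution of the subproblem that defines $G_j$. Therefore
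\[
  \cost(F')\le\cost(G^{(o)})\le\sum_j\cost(C_j)\le(1+3\delta)\,\cost(\tilde F^*)+2\delta\,\cost(\tilde F).
\]
This holds for every shift. Taking expectations and using Lemmas~\ref{lem:light} and~\ref{lem:points} proves the claim.
\end{proof}

The costs that the algorithm compares may be irrational. Each is a sum of nonnegative terms, and we evaluate every term to relative error $\delta/|X|^2$. Then the dynamic program and the choice of the offset lose a factor $1+O(\delta)$. So do the at most $|X|^2$ cycle cancellations in step (5), taken together. This changes only the constant $c$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\delta\le1/(2c)$, and let $F_t$ be the flow after $t$ rounds. The star has cost at most $dn\Delta U$. By Lemma~\ref{lem:round} and induction,
\[
  \Ex[\cost(F_\kappa)]\le\frac{1+c\delta}{1-c\delta}\,\opt+2^{-\kappa}dn\Delta U\le(1+4c\delta)\,\opt+\delta\le(1+5c\delta)\,\opt ,
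\]
where the last step uses $\opt\ge1$. Let $\delta$ be the largest power of two that is at most $\eps/(10c)$. Markov's inequality, applied to the nonnegative variable $\cost(F_\kappa)-\opt$, gives the stated probability.
\end{proof}

\subsection{Graphs of Bounded Treewidth}\label{sec:tw}

The geometry was used only to obtain layers with few exits. A tree decomposition provides such layers directly.

\begin{theorem}
Consider \bt\ in a connected graph with positive integer edge lengths, given with a tree decomposition of width $w$, for a cost function satisfying \eqref{eq:regular}. A $(1+\eps)$-approximation can be computed deterministically in time $2^{O(w/\eps+w\log w)}N^{O(1)}$.
\end{theorem}
\begin{proof}
By duplicating bags, we may assume that the decomposition is a rooted binary tree. Build a layer graph with one layer per bag. Its moves are the edges of the graph inside the bag, and its lifts, of length zero, join the copies of a vertex in adjacent bags. Put each mass on one copy of its terminal.

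This does not change the optimum. Projecting a flow does not increase its cost. Conversely, we can place each edge of a flow in one bag and balance the copies of each vertex along the lifts, which form a tree.

Start from the feasible flow on a spanning tree, whose cost is at most $2^{N^{O(1)}}\opt$. In each round, run steps (4) and (5) in the layer graph, without the lightness condition and without projecting. A state of the dynamic program consists of the values on at most $w+1$ lifts, and each layer has $2^{O(w+w\log w)}$ forests. By Lemma~\ref{lem:digits}, a round turns a flow of cost $y$ into one of cost at most $(1+O(\delta))\,\opt+O(\delta)\,y$. For $\delta$ a small constant times $\eps$, polynomially many rounds suffice.
\end{proof}

\section{Conclusions}

We studied the problem of moving mass from sources to sinks through a branching network, at cost $x^\alpha$ per unit length. (1) Shifting an exponential grid over the flow values reduces this problem, in any graph, to subproblems with constantly many values. (2) In fixed dimension the reduction gives a randomized EPTAS for arbitrary masses. (3) On graphs of bounded treewidth it gives a deterministic EPTAS.

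We have not proved a lower bound on the dependence on $\eps$, and we do not know how to derandomize the geometric scheme when the coordinates are exponentially large. Our constants deteriorate as $\alpha$ approaches $0$ or $1$. Cost functions with long flat or linear stretches, such as the rent-or-buy cost $\min\{x,M\}$, violate \eqref{eq:regular} and seem to need a further idea. Finally, Lemma~\ref{lem:digits} holds in every graph. It would be interesting to know whether it leads to an approximation scheme for planar graphs, or to a constant ratio for general graphs with many sources and many sinks.

\end{document}
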